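# Lines on Fano manifolds of large pseudoindex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complex Fano $n$-fold of Picard number one has index equal to its pseudoindex if the pseudoindex exceeds $(n+2)/3$, or if $n\le4$. This settles the remaining cases in the classification of Fano manifolds of pseudoindex $n-1$ and $n-2$. It also extends Shokurov's theorem on the existence of lines to dimension four. The main tool is a presentation of the second homology of any Fano $n$-fold by rational curves of anticanonical degree at most $n+2$.

## 1. Introduction

Let $X$ be a complex Fano manifold of dimension $n$ and Picard number $\rho_X$. The *degree* of a curve $C$ is $-K_X\cdot C$. The *index* $i_X$ is the largest integer dividing $K_X$ in $\operatorname{Pic}X$. The *pseudoindex* $\iota_X$ is the least degree of a rational curve. Thus $i_X$ divides $\iota_X$.

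When $\rho_X=1$, the equality $i_X=\iota_X$ says that $X$ contains a *line*: a rational curve having intersection number one with the ample generator of $\operatorname{Pic}X$. Whether a line always exists is a long-standing question (see [Ko, V.1]). The main known results are these.

- Lines exist when $n=3$, by Shokurov [Sh] and the classification of Fano threefolds.
- If $\iota_X\ge n+1$, then $X$ is $\mathbb P^n$, by Cho, Miyaoka and Shepherd-Barron [CMSB]. If $\iota_X=n$, then $X$ is a quadric, by Miyaoka [Mi] and Dedieu–Höring [DH].
- Manifolds of *index* $n-1$ and $n-2$ are classified by Fujita [Fu] and Mukai [Mu, Me]. For *pseudoindex* $n-1$ and $n-2$, Watanabe [Wa] treats the case $\rho_X\ge2$ and records the full classification as open.

The recent proof of the generalized Mukai conjecture [OA] bounds $\rho_X$ in terms of $\iota_X$, but does not decide these cases when $\rho_X=1$. To my knowledge, no general existence theorem for lines was known for $n\ge4$ and $2\le\iota_X\le n-1$.

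**Theorem A.** *Let $X$ be a Fano $n$-fold with $\rho_X=1$. If $\iota_X>(n+2)/3$, or if $n\le4$, then $i_X=\iota_X$. In particular, every Fano fourfold of Picard number one contains a line.*

**Corollary B.** *Let $X$ be a Fano $n$-fold with $n\ge4$.*

1. *If $\iota_X=n-1$, then $X$ is a del Pezzo manifold. That is, $X$ is a sextic in $\mathbb P(1^n,2,3)$, a quartic in $\mathbb P(1^{n+1},2)$, a cubic, an intersection of two quadrics, a linear section of $\mathrm{Gr}(2,5)$, or $\mathbb P^2\times\mathbb P^2$.*
2. *If $\iota_X=n-2$ and $\rho_X=1$, then $i_X=n-2$, so $X$ is on Mukai's list.*

Together with [Wa], this completes the classification for $\iota_X\ge n-2$. (The fourfold $\mathbb P^1\times\mathbb P^1\times\mathbb P^2$, which arises in the product case of [Wa], should be added to the list there.)

Let $\overline M$ be the space of nonconstant unmarked genus-zero stable maps to $X$, and let $\overline M_d$ be its part of degree $d$. Its *boundary* consists of the maps with reducible domain.

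An *additive invariant* with values in an abelian group $\Lambda$ is a function $\varphi:\overline M\to\Lambda$ that is constant on connected components and satisfies
$$\varphi(f)=\sum_i\varphi(f|_{C_i}).$$
Here $C_i$ runs over the non-contracted components of the domain. Additive invariants *in degrees $\le d$* are defined in the same way.

**Theorem C.** *Let $X$ be any Fano $n$-fold. Every additive invariant in degrees $\le n+2$ is induced by a unique homomorphism $H_2(X,\mathbb Z)\to\Lambda$. Equivalently, $H_2(X,\mathbb Z)$ is the abelian group generated by the connected components of the spaces $\overline M_d$ with $d\le n+2$, subject only to the relations $[f]=\sum_i[f|_{C_i}]$ in those degrees.*

Theorem A follows by applying this to $\varphi=\lfloor\deg/\iota_X\rfloor$. One case in dimension four needs an extra argument.

**Related work.** It was recently proved that rational curves generate $H_2(X,\mathbb Z)$ for rationally connected $X$ [Wu, HW, TX, IH]. That statement is not new here, although our construction reproves it. We also need to know that all *relations* come from genus-zero deformations, and to bound their degree. Results on algebraic equivalence such as [KT] allow auxiliary curves of arbitrary genus and degree, so they do not suffice.

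Section 2 proves the genus-zero statement. It belongs to the circle of ideas in which continuous maps are made holomorphic by grafting rational curves [Go, DGX, HW], and it uses loops of rational curves as in [LS]. Section 3 bounds the degree, and Section 4 proves Theorem A. None of the 2026 preprints is used in the proofs.

We use the standard theory of free and very free curves [Ko, II.3, II.7, IV.3]. We also use that Fano manifolds are rationally connected, and that rationally connected manifolds are simply connected. Smoothness of a space of stable maps always refers to the stack.

## 2. Additive invariants are homological

**Theorem 2.1.** *Let $X$ be a smooth projective rationally connected variety. Then $H_2(X,\mathbb Z)$ is generated by rational curves, and every additive invariant $\varphi$ is induced by a homomorphism on $H_2(X,\mathbb Z)$.*

Let $V\subset\operatorname{Hom}(\mathbb P^1,X)$ be the manifold of very free maps. The evaluation $(e_0,e_\infty):V\to X\times X$ is a submersion.

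For a loop $F:S^1\to V$, write $F(z,t)=F(z)(t)$ and $\bar F(z,t)=F(z,1/t)$. Write $[F]$ and $\varphi(F)$ for the class and the invariant of the curve $F(z)$. They do not depend on $z$.

A *chain* is a sequence $\lambda=(F_1,\dots,F_m)$ of continuous loops in $V$ such that $e_\infty F_j=e_0F_{j+1}$, and such that $e_0F_1$ and $e_\infty F_m$ are constant. The cylinders
$$S^1\times[0,\infty]\to X,\qquad (z,t)\mapsto F_j(z,t),$$
fit together into a sphere, with class $[\lambda]\in H_2(X,\mathbb Z)$. We orient the cylinder so that $(z,t)\mapsto zt\in\mathbb P^1$ has degree one.

A chain is *analytic* if all $F_j$ extend holomorphically to an annulus $U\supset S^1$. Every chain is homotopic to an analytic one. Moreover, homotopic analytic chains are joined by a continuous family of chains holomorphic on a fixed annulus.

To see this, view a chain as a loop in a fibre of the submersion $V\times_X\dots\times_XV\to X\times X$. Embed the source real-analytically in a Euclidean space. Then convolve the loop with the heat kernel for a short time, and take the nearest-point projection back to the fibre. This works uniformly in compact families.

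### Gluing

We allow slightly more general data. Let $F_1,\dots,F_m:U\to V$ be holomorphic and let $t_j\in\{0,\infty\}$. Assume
$$F_1(z,0)\equiv x,\qquad F_j(z,t_j)=F_{j+1}(z,0),\qquad F_m(z,t_m)\equiv y.$$
Put $\gamma_0=x$ and $\gamma_j(z)=F_j(z,t_j)$. Call $F_j$ *active* if $t_j=\infty$ and *idle* if $t_j=0$.

Circles in $U$ of radii $s_0<\dots<s_m$ cut $\mathbb P^1$ into a disc $D_0$, annuli $D_1,\dots,D_m$, and a disc $D_{m+1}$. Thicken these slightly to closed regions $D_j^+$, so that the overlaps $O_j=D_j^+\cap D_{j+1}^+$ are disjoint annuli.

Let $\mathcal A(D,N)$ denote the space of continuous maps $D\to N$ that are holomorphic in the interior. It is a complex Banach manifold, whose tangent space at $f$ is the corresponding space of sections of $f^*T_N$ [Fo, Theorem 1.1]. Set
$$\mathcal B=\mathcal A(D_0^+,X)\times\prod_{j=1}^m\mathcal A(D_j^+,V)\times\mathcal A(D_{m+1}^+,X),\qquad 
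\mathcal P=\prod_{j=1}^m\mathcal A(O_{j-1}\sqcup O_j,\mathbb P^1).$$

Let $\mathcal S\subset\mathcal B\times\mathcal P$ consist of the pairs $\big((u,G_1,\dots,G_m,v),(p_j)\big)$ for which consecutive maps in the list
$$u(z),\quad G_1(z,p_1(z)),\quad\dots,\quad G_m(z,p_m(z)),\quad v(z)$$
agree on the corresponding overlap. It contains $(b^0,p^0)$, where $b^0=(x,F_1,\dots,F_m,y)$ and $p_j^0$ equals $0$ on $O_{j-1}$ and $t_j$ on $O_j$.

**Lemma 2.2.** *A neighbourhood of $(b^0,p^0)$ in $\mathcal S$ is biholomorphic over $\mathcal P$ to $B\times\mathcal P^0$. Here $B$ is a ball in a Banach space, $\mathcal P^0$ is a neighbourhood of $p^0$, and $(b^0,p^0)$ corresponds to $(0,p^0)$.*

*Proof.* In charts, $\mathcal S$ is the zero set of a holomorphic map with values in the sum over $j$ of the spaces of sections of $\gamma_j^*T_X$ on $O_j$. By the implicit function theorem, it suffices to find a bounded right inverse of its derivative in the $\mathcal B$ direction.

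Surjections of vector bundles on $U$ split. Hence we can prescribe independently the variations of the two end values of an active $F_j$. For an idle $F_j$, we can prescribe the variation of its common end value.

Trivialize $\gamma_j^*T_X$ on $U$, using a constant frame if $\gamma_j$ is constant. Laurent expansion writes a section $\eta$ on $O_j$ as $\eta_+-\eta_-$. Here $\eta_+$ extends holomorphically inward, $\eta_-$ extends outward through $\infty$, and both depend boundedly on $\eta$.

Vary the outer end of piece $j$ by $\eta_+$, and the inner end of piece $j+1$ by $\eta_-$. If one of these pieces is idle, pass the same variation on to the next piece. Stop on reaching a disc or an active piece; in the latter case keep its other end fixed. This produces $\eta$ on $O_j$ and zero on every other overlap. ∎

If each $p_j$ is the restriction of a meromorphic function on $D_j^+$, a point of $\mathcal S$ defines a morphism $\mathbb P^1\to X$. The lemma imposes no condition on these functions away from the overlaps.

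### The invariant of a chain

Let $\lambda$ be an analytic chain. Choose radii $s_0<r_1<s_1<\dots<r_m<s_m$ in $U$. A sequence of morphisms $g_k:\mathbb P^1\to X$, defined for $k\gg0$, *realizes* $\lambda$ if the following two conditions hold.

- On a fixed neighbourhood of each $D_j$, $1\le j\le m$, we have $g_k(z)=G_{j,k}\big(z,(z/r_j)^k\big)$, where the holomorphic maps $G_{j,k}$ to $V$ converge uniformly to $F_j$.
- On fixed neighbourhoods of $D_0$ and $D_{m+1}$, the maps $g_k$ converge uniformly to $x$ and $y$.

Let $\Lambda^\infty$ be the group of sequences in $\Lambda$ modulo those that are eventually zero.

**Lemma 2.3.** *Realizing sequences exist. For large $k$ they satisfy*
$$[g_k]=[\lambda]+k\sum_j[F_j].\tag{1}$$
*The element*
$$\Theta(\lambda)=\Big(\varphi(g_k)-k\sum_j\varphi(F_j)\Big)_k\in\Lambda^\infty$$
*depends only on the homotopy class of the chain. In particular, it is defined for all continuous chains.*

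*Proof.* The parameters $p_k=((z/r_j)^k)_j$ tend to $p^0$ in $\mathcal P$. Hence the points $(0,p_k)\in B\times\mathcal P^0$ give a realizing sequence.

Given two realizing sequences, choose a thickening on which both are defined. For large $k$, both give points of the connected set $B\times\{p_k\}$. They therefore have the same value of $\varphi$.

Now change the radii slightly, and change $\lambda$ slightly in the uniform topology on the annulus. The regions $D_j^+$ still contain neighbourhoods of the new regions. The new chain corresponds to some $(w,p^0)\in B\times\mathcal P^0$, and it is realized by $(w,p_k')$, where $p'_k$ uses the new radii. For large $k$, moving $w$ and the $r_j$ linearly joins this point to $(0,p_k)$. So $\Theta$ is locally constant in the chain and the radii. This proves homotopy invariance and independence of the radii.

For (1), modify $(z/r_j)^k$ radially so that it equals $0$ and $\infty$ on the two boundary circles of $D_j$. Substitute these functions into the $F_j$, and use the constants $x,y$ on the discs. For large $k$, the resulting continuous sphere is uniformly close to $g_k$, hence homotopic to it.

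Deform the first argument of each $F_j$ from $z$ to $z/|z|$. The $j$-th piece becomes the cylinder $(z,t)\mapsto F_j(z,z^kt)$. In $S^1\times\mathbb P^1$, the cylinders $(z,z^kt)$ and $(z,t)$ have the same boundary, and their difference has class $k[\mathbb P^1]$. This gives (1). ∎

**Lemma 2.4.** *If $\lambda'$ is obtained from a chain $\lambda$ by inserting a consecutive pair $(F,\bar F)$, then $\Theta(\lambda')=\Theta(\lambda)$.*

*Proof.* By simultaneous approximation, we may assume that $\lambda$ and $F$ are analytic. Choose radii for $\lambda'$. Let $r<r'$ be the radii assigned to $F$ and $\bar F$, and let $D$ be the union of their two annuli.

Apply Lemma 2.2 to $\lambda$ with $F$ inserted as a single idle piece on $D$. On the active pieces use $(z/r_j)^k$. On $D^+$ use $\varepsilon h_k$, where
$$h_k(z)=\frac1{(r/z)^k+(z/r')^k},\qquad |\varepsilon|<2.$$
These functions tend uniformly to $0$ on both overlaps of $D^+$. Let $g_{k,\varepsilon}$ be the morphism given by the centre of $B$. We compare its values at $\varepsilon=1$ and $\varepsilon=0$.

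*The sequence $g_{k,1}$ realizes $\lambda'$.* Near the first and second annuli of $D$, respectively, write
$$h_k=\frac{t}{1+(z/r')^kt}\ \text{ with } t=(z/r)^k,\qquad 
h_k=\frac1{t+(r/z)^k}\ \text{ with } t=(z/r')^k.$$
These Möbius transformations of $t$ converge uniformly to $t$ and $1/t$, as required.

*Degeneration at $\varepsilon=0$.* The function $h_k$ has $2k$ simple poles $z_a$ in $D$. The family $g_{k,\varepsilon}$ extends holomorphically to the blow-up of $\mathbb P^1\times\{|\varepsilon|<2\}$ at the points $(z_a,0)$. Its central fibre is $g_{k,0}$ with $2k$ curves attached, the one at $z_a$ being a small deformation of $F(z_a)$. Therefore
$$\varphi(g_{k,1})=\varphi(g_{k,0})+2k\,\varphi(F).\tag{2}$$

*Comparison with $\lambda$.* Absorb $D$ into the preceding region, and let $g_k$ realize $\lambda$ for the resulting radii. Then $g_k\to e_0F$ uniformly on $D^+$, if the thickening is small enough.

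The map $e_0:\mathcal A(D^+,V)\to\mathcal A(D^+,X)$ is a split submersion at $F$. We can therefore write $g_k=e_0G_k$ on $D^+$ with $G_k\to F$. Thus $g_k$ and $g_{k,0}$ solve the same gluing problem with the same parameter, and both solutions tend to $b^0$. Lemma 2.2 gives $\varphi(g_k)=\varphi(g_{k,0})$ for large $k$. Together with (2), this proves the lemma. ∎

### From spheres to chains

Call a continuous map $u:\mathbb P^1\to X$ *good* if every latitude loop $u_s(z)=u(sz)$, for $s\in[0,\infty]$, lifts through $e_0$ to a loop in $V$.

Since $(e_0,e_\infty)$ is a submersion, a liftable loop has a neighbourhood in the loop space with a continuous lift $\gamma\mapsto F_\gamma$ for which $e_\infty F_\gamma$ is independent of $\gamma$. In particular, being good is an open condition.

**Lemma 2.5.** *Every continuous map $\mathbb P^1\to X$ is homotopic to a good one. Homotopic good maps are homotopic through good maps.*

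*Proof.* We first find an open set $V_1\subset V$ such that $e_0:V_1\to X$ is surjective with connected general fibre. We use Kollár's device of attaching all conjugates of a curve [Ko2].

Every point of $X$ lies on a very free curve. Choose components $W_1,\dots,W_l$ of $V$ whose images under $e_0$ cover $X$, with $l\ge2$ and repetitions allowed. Over a dense Zariski open set $X^\circ$, all the maps $W_i\to X$ are topological fibre bundles.

For $x\in X^\circ$, take one curve from each connected component of each fibre $(W_i)_x$. Attach these curves at $0$ to a contracted component carrying a marked point. The resulting combs form a connected family for fixed $x$, and also as $x$ varies.

These combs are smooth points of $\overline M_{0,1}(X)$ and of its evaluation map. They therefore lie in one irreducible component $N$, and they single out a monodromy-invariant irreducible component of the general fibre $N_x$. Monodromy is transitive on these components because $N$ is irreducible. So $N_x$ is irreducible, and $V_1=\{f\in V:(f,0)\in N\}$ has connected general fibre.

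For surjectivity, take any $x'\in X$. Some $W_i$ contains a curve through $x'$ and a point of $X^\circ$. Use it as a tooth of one of the combs above. Smooth that comb to a very free curve still passing through $x'$, and move the marking to $x'$. This shows $x'\in e_0(V_1)$.

Shrink $X^\circ$ so that $V_1$ is a fibre bundle with connected fibres over it. Choose $\delta>0$ so that $V_1\to X$ has a section over every ball of radius $\delta$. A loop lifts if it can be divided into arcs of diameter less than $\delta$ with division points in $X^\circ$. Indeed, we lift each arc and join the lifts near the division points.

Given a smooth homotopy of spheres, choose meridians so close that every latitude arc spanning two gaps has image of diameter less than $\delta$. After a small perturbation, the poles never map into $X\setminus X^\circ$. After a further perturbation, no latitude has two of its meridian points mapped into $X\setminus X^\circ$. This follows from transversality: the condition has real codimension at least four, and the latitudes depend on two parameters.

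Every sphere in the perturbed homotopy is good. Both assertions follow, using openness at the ends for the second. ∎

### Proof of Theorem 2.1

Let $u$ be good. Divide $[0,\infty]$ into intervals $[a,b]$, each carrying a continuous family of loops $F_s$ in $V$ with $e_0F_s=u_s$ and $e_\infty F_s$ independent of $s$. Concatenate the pairs $(F_a,\bar F_b)$ to obtain a chain $\lambda(u)$.

The homotopies $F_s(z,t)$ show that $[\lambda(u)]=[u]$. Since $H_2(X,\mathbb Z)=\pi_2(X)$, formula (1) proves that rational curves generate $H_2(X,\mathbb Z)$.

The element $I(u)=\Theta(\lambda(u))$ is independent of the choices. Subdividing an interval at $s$ inserts $(\bar F_s,F_s)$, which has no effect by Lemma 2.4. For two families $F,F'$ on $[a,b]$, consider the homotopy
$$(F_a,\bar F_s,F'_s,\bar F'_b),\qquad a\le s\le b.$$
By Lemma 2.4, its two ends give the same invariants as $(F_a',\bar F_b')$ and $(F_a,\bar F_b)$.

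The local lifts depend continuously on the loop, so $I$ is locally constant on good maps. By Lemma 2.5, $I(u)$ depends only on $[u]$.

Next we claim that, for a very free map $f$, the element $I(f)$ is the constant sequence $\varphi(f)$. The identity of $\mathbb P^1$ is good, with lifts in $\operatorname{Aut}\mathbb P^1$. Take a chain $\lambda$ of length $m$ for it, consisting of loops of automorphisms. Then $f\circ\lambda$ is a chain for $f$.

Make $\lambda$ analytic by a homotopy, and let $g_k:\mathbb P^1\to\mathbb P^1$ realize it. Then $f\circ g_k$ realizes $f\circ\lambda$. By (1), $g_k$ has mapping degree $1+km$. A cover of $\mathbb P^1$ degenerates to a union of copies of $\mathbb P^1$, so $\varphi(f\circ g_k)=(1+km)\varphi(f)$. This proves the claim. Hence homologous very free curves have the same invariant.

Finally, suppose $\sum[f_i]=\sum[f_j']$ for arbitrary rational curves. Any rational curve can be smoothed to a very free one after attaching suitable very free curves. Moving those attached curves to the other side, we may assume all terms are very free.

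Deform the curves on each side to pass through a common general point, and smooth their union. This gives two homologous very free curves, so $\sum\varphi(f_i)=\sum\varphi(f_j')$. ∎

## 3. Relations occur in degree at most $n+2$

Bend-and-break says that a large family of rational curves has nonempty boundary. We show that one more parameter forces the boundary to be connected.

In this section and the next, a *family* is a smooth connected projective variety $Y$ with a morphism to the stack $\overline M_{0,2}(X)$ that is generically finite onto its image, and whose general member has irreducible domain.

Let $\pi=(\mathrm{ev}_1,\mathrm{ev}_2):Y\to X\times X$, and let $\psi_1,\psi_2$ be the cotangent lines at the markings. By [LP, Theorem 1], applied after embedding $X$ in projective space,
$$\psi_1+\psi_2\sim_{\mathbb Q}\Delta.\tag{3}$$
Here $\Delta$ is an effective divisor whose support is exactly the locus where the markings lie on different components.

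**Lemma 3.1.**

1. *If $\mathrm{ev}_i$ is constant on an irreducible curve $C\subset Y$, then $\psi_i\cdot C\ge0$.*
2. *If $\dim Y>0$, $\mathrm{ev}_1$ is constant, and $\psi_2$ is pseudoeffective, then $\Delta$ is big.*

*Proof.* (1) Suppose the component carrying the marking is generically contracted along $C$. After a finite base change, $\psi_i$ is then pulled back from a space $\overline M_{0,r}$ of stable curves, where it is nef. Otherwise, the first derivative at the marking that is not identically zero along $C$ is a nonzero section of $\psi_i^{\otimes k}\otimes T_xX$, where $k>0$ and $x=\mathrm{ev}_i(C)$.

(2) Outside $\Delta$, the component carrying both markings has a coordinate $t$ taking them to $0$ and $\infty$. It is unique up to scale. Fix local coordinates at the point $\mathrm{ev}_1(Y)$. The $k$-th Taylor coefficients of the map at $t=0$ are sections of $\psi_1^{\otimes k}$ on $Y\setminus\Delta$.

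Finitely many of these coefficients determine a parametrized map of the given degree. They therefore define a generically finite rational map from $Y$ to a weighted projective space. For $c\gg0$ they extend to sections of $k(\psi_1+c\Delta)$, so $\psi_1+c\Delta$ is big. Adding $\psi_2$ and using (3) shows that $\Delta$ is big. ∎

Let $Y\to S$ be the Stein factorization of $\pi$, and let $\Gamma$ be a general fibre.

**Lemma 3.2.** *If $\dim\Gamma\ge1$, then $\Delta\ne\emptyset$ and every connected component of $\Delta$ meets $\Gamma$. If $\dim\Gamma\ge2$, then $\Delta$ is connected.*

*Proof.* By Lemma 3.1, $\Delta|_\Gamma$ is nef and big. It is therefore nonempty, and it is connected if $\dim\Gamma\ge2$. In particular, some connected component $\Delta'$ of $\Delta$ dominates $S$. It remains to exclude a connected component $\Delta''$ whose image has dimension $s<\dim S$. We give both components their multiplicities in $\Delta$.

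Let $A$ be the pullback of a very ample divisor on $S$. Cut $Y$ by $s$ general members of $|A|$ and by $\dim Y-2-s$ general very ample divisors. Bertini's theorem gives a smooth irreducible surface $T$.

On $T$, the class $A$ is nef and numerically nonzero, and $A\cdot\Delta'>0$. The divisor $D=\Delta''|_T$ is nonzero and contracted by $\pi$. Thus $A\cdot D=0$, while Lemma 3.1 gives $D^2=\Delta\cdot D\ge0$.

The Hodge index theorem now gives $D\equiv cA$ with $c>0$. Hence $D\cdot\Delta'>0$, contradicting disjointness. ∎

Let $R\subset\overline M$ be irreducible, closed, and not contained in the boundary. Write $\partial R$ for its intersection with the boundary.

The forgetful maps are flat, so the preimage of $R$ in $\overline M_{0,2}(X)$ is irreducible of dimension $\dim R+2$. Choose a family $Y_R$ mapping onto it. The image of $\Delta$ in $R$ is exactly $\partial R$. Indeed, a reducible curve can be marked on different components. Conversely, by stability, each side of a node separating the two markings contains a non-contracted component.

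Since $\dim(X\times X)=2n$, Lemma 3.2 gives
$$\dim R\ge2n-1\ \Longrightarrow\ \partial R\ne\emptyset,\qquad 
\dim R\ge2n\ \Longrightarrow\ \partial R\text{ is connected}.\tag{4}$$

Now let $X$ be Fano, and let $\varphi$ be an additive invariant in degrees less than $d$. Summing over components defines $\varphi$ on the boundary of $\overline M_d$. This function is locally constant. To see this, cover the boundary by the images of the finitely many proper maps that glue two stable maps of smaller degree. The function is constant on each connected component of their sources.

**Proposition 3.3.** *Let $d\ge n+2$. Suppose $\varphi$ is constant on $\partial R$ for each irreducible component $R$ of $\overline M_d$ not contained in the boundary. Then $\varphi$ extends uniquely to an additive invariant in degrees $\le d$. The supposition always holds if $d\ge n+3$.*

*Proof.* Every such $R$ has dimension at least $d+n-3$. By (4), $\partial R$ is nonempty, and it is connected if $d\ge n+3$. We must assign to $R$ its boundary value. It remains to check that two components through a point $f:\mathbb P^1\to X$ receive the same value.

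The completed local ring of $\operatorname{Hom}(\mathbb P^1,X)$ at $f$ is a quotient of a power series ring in $h^0(f^*T_X)$ variables by $h^1(f^*T_X)$ equations. By Grothendieck's connectedness theorem [SGA2, XIII.2.1], any two of its branches are joined by a sequence of branches in which consecutive ones meet in dimension at least
$$h^0-h^1-1=d+n-1.$$
After dividing by $\operatorname{Aut}\mathbb P^1$, it therefore suffices to treat distinct components $R,R'$ that share an irreducible closed set $W$, not contained in the boundary, with
$$\dim W\ge d+n-4\ge2n-2.$$

If $\partial W\neq\emptyset$, the boundary values of $R$ and $R'$ agree. Otherwise Lemma 3.2 shows that $Y_W\to X\times X$ is generically finite onto its image. Since $\dim Y_W\ge 2n$, it is dominant. A general member of $W$ is then very free, so it is a smooth point of $\overline M$. This is impossible, since it lies on both $R$ and $R'$. ∎

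**Proof of Theorem C.** By Proposition 3.3 and induction, an additive invariant in degrees $\le n+2$ extends uniquely to all degrees. Apply Theorem 2.1. ∎

## 4. Existence of lines

Write $\iota=\iota_X$ and set
$$\varphi(f)=\left\lfloor\frac{\deg f}{\iota}\right\rfloor .$$
This is additive in degrees less than $3\iota$. Indeed, a reducible stable map of such a degree has exactly two non-contracted components. Each has degree in $[\iota,2\iota)$, and their total degree lies in $[2\iota,3\iota)$.

Suppose $3\iota>n+2$. Theorem C gives a homomorphism $H_2(X,\mathbb Z)\to\mathbb Z$ taking the value $1$ on a rational curve $C$ of degree $\iota$. Since $X$ is Fano,
$$\operatorname{Pic}X=H^2(X,\mathbb Z)=\operatorname{Hom}(H_2(X,\mathbb Z),\mathbb Z).$$
So some line bundle has intersection number one with $C$. If $\rho_X=1$, this bundle generates $\operatorname{Pic}X$, and $i_X=\iota$.

Theorem A is trivial if $\iota=1$. The only case left is $n=4$, $\iota=2$. There $\varphi$ is additive in degrees $\le5$, and the same conclusion follows once we extend it to degree $6=n+2$.

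On the boundary of $\overline M_6$, the sum of the invariants of the components is $2$ for degree type $(3,3)$. It is $3$ for the *even* types $(2,4)$ and $(2,2,2)$. By Proposition 3.3, the following statement finishes the proof.

**Proposition 4.1.** *Let $X$ be a Fano fourfold with $\rho_X=1$ and $\iota_X=2$. Let $R$ be an irreducible component of $\overline M_6$ not contained in the boundary. Then $\partial R$ cannot contain both a map of type $(3,3)$ and a map of even type.*

*Proof.* Suppose it does. On $Y=Y_R$, write $\Delta=\Delta'+\Delta''$, where $\Delta'$ has type $(3,3)$ and $\Delta''$ has even type. These divisors are nonzero, and they are disjoint because the boundary function is locally constant.

We have $\dim Y\ge9$. By Lemma 3.2, the general fibre $\Gamma$ is a curve meeting both divisors. In particular, $\pi$ is dominant. Let $\Gamma$ lie over a general pair $(x,y)$, and choose $b\in\Gamma\cap\Delta''$.

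*Step 1: the stable map $b$.* Rational curves of degree at most six through $x$ or $y$ are free. One through both points is very free, so it has degree at least five.

A free curve $f$ of degree two has $f^*T_X=\mathcal O(2)\oplus\mathcal O^3$. It is immersed with trivial normal bundle, and it is birational onto its image because $\iota_X=2$. The universal family $\mathcal U\to\mathcal H$ of such curves has étale evaluation map $\mathcal U\to X$. Hence the pairs of points joined by a chain of two such curves form a set of dimension at most six. This set does not contain $(x,y)$.

It follows that every non-contracted component of $b$ lies on the path between its markings. By stability, $b$ is a chain without contracted components, marked on its two end components. At least one end component has degree two. Exchanging the markings if necessary, assume it is the component $P$ marked at $y$.

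*Step 2: a transverse curve through $y$.* The map $\mathcal U\to X$ has degree at least two. Otherwise it is an open immersion. The closure of the preimage of a divisor in $\mathcal H$ would then miss a general member of $\mathcal H$, contradicting $\rho_X=1$.

Near the general point $y$, each sheet of $\mathcal U\to X$ defines a foliation by curves. If two sheets have the same tangent line at a general point, they define the same foliation. They then define the same curve germs, so they coincide. (This is an elementary case of [HM].)

Hence there is a free curve $\nu:\mathbb P^1\to X$ of degree two with $\nu(0)=y$ whose tangent line there differs from that of $P$.

*Step 3: a surface.* The map $\pi$ is smooth along $\Gamma$. Thus $Y\times_{X\times X}(\{x\}\times\mathbb P^1)$, formed using $\nu$, is a smooth surface along $\Gamma$. Let $T$ be a resolution of the component containing $\Gamma$ that is an isomorphism near $\Gamma$.

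Then $T$ is a family with $\mathrm{ev}_1=x$ and $\mathrm{ev}_2=\nu\circ w$ for a morphism $w:T\to\mathbb P^1$. From now on all divisors are taken on $T$. Both $\Delta'$ and $\Delta''$ remain nonzero, and $\psi_1$ is nef.

The conormal bundle of $\nu$ is trivial. Choose a section of it that does not annihilate the tangent line of $P$ at $y$. Pairing it with the derivative at the second marking gives a section $\sigma$ of $\psi_2$ with $\sigma(b)\ne0$.

By Lemma 3.1, $\Delta$ is big. The positive part of its Zariski decomposition is supported on $\Delta'\sqcup\Delta''$ and has positive square. So one of $\Delta',\Delta''$ supports a divisor of positive square. By the Hodge index theorem, the other has negative definite intersection matrix. We exclude both possibilities.

*Step 4: $\Delta'$ is not negative definite.* Let $C$ be a component of $\Delta'$. We claim that $\psi_2\cdot C\ge0$. If the component carrying the second marking is generically contracted, this follows as in Lemma 3.1.

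Otherwise that component has degree three, so it cannot map into the degree-two curve $\nu(\mathbb P^1)$. Take its first derivative normal to the branch of $\nu$ at $w$ that is not identically zero along $C$. On the normalization of $C$, this is a nonzero section of
$$\psi_2^{\otimes k}\otimes w^*N_\nu\cong(\psi_2^{\otimes k})^{\oplus3}$$
for some $k>0$. The claim follows. Therefore $(\Delta')^2=(\psi_1+\psi_2)\cdot\Delta'\ge0$.

*Step 5: $\Delta''$ is not negative definite.* Write $\operatorname{div}\sigma=E''+E_0$, where $E''$ is supported on $\Delta''$ and $E_0$ has no component in $\Delta''$. For every component $C$ of $\Delta''$, relation (3) gives
$$(\Delta''-E'')\cdot C=(\psi_1+E_0)\cdot C\ge0.$$
If the intersection matrix were negative definite, this would imply $E''\ge\Delta''$. But $b\in\Delta''$ and $\sigma(b)\ne0$. This contradiction proves the proposition, and with it Theorem A. ∎

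**Proof of Corollary B.** For $n\ge5$ we have $n-2>(n+2)/3$. Hence Theorem A applies whenever $n\ge4$, $\rho_X=1$ and $\iota_X\ge n-2$. The classifications by index [Fu, Mu, Me] then give the result.

If $\rho_X\ge2$, then $\iota_X\le n/2+1$ by [Wi], with equality only for $\mathbb P^{n/2}\times\mathbb P^{n/2}$ by [Oc, Corollary 4.3]. So $\iota_X=n-1$ forces $X=\mathbb P^2\times\mathbb P^2$. ∎

The existence of lines in general remains open. The first case not decided by Theorem A is $n=5$, $\iota_X=2$.
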